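\documentclass[12pt,letterpaper,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\Van}{Van}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\bfxi}{\boldsymbol{\xi}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\Bess}{\mathrm{Bess}_{\beta,a}}

\begin{document}

\title[$\beta$-ensembles with rough weights]
{Bulk and hard edge correlations\\ of $\beta$-ensembles with rough weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the local correlations of $\beta$-ensembles, for every
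$\beta>0$, when the Jacobi weight is replaced by a general measure.  The
measure need not be smooth or absolutely continuous.  Given the global level
density and a Szeg\H{o} condition at one point, we show that the levels near
that point obey the Sine law (in the bulk) or the Bessel law (at a hard edge)
if and only if the measure is tangent there to Lebesgue measure or to a power
weight, respectively.  All correlation functions then converge uniformly on
compacta.  An external field is allowed, provided it has a H\"older expansion
at the point in question.  In particular, the universality theorems of
Lubinsky and Totik for regular measures on a finite union of intervals extend
from $\beta=2$ to all $\beta$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The local correlations of the levels of a large random matrix are expected to
retain very little information about the ensemble.  Due\~nez~\cite{Du} studied
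this question for the Jacobi ensembles
\begin{equation}\label{eq:jacobi}
 d\nu\propto\prod_{1\le j<k\le R}|x_j-x_k|^\beta
 \prod_{j=1}^R(1-x_j)^a(1+x_j)^b\,dx_j\quad\text{on }[-1,1]^R,
\end{equation}
which arise from compact symmetric spaces.  For $\beta=1,2,4$ and all $a,b>-1$
he obtained the Sine kernel inside the interval, and at $x=1$ a Bessel kernel
depending only on $\beta$ and $a$.  The proof rests on the asymptotics of
Jacobi polynomials, so it is tied both to the weight and to the three classical
values of $\beta$.

For $\beta=2$ the restriction on the weight has since disappeared.  After the
work of Kuijlaars and Vanlessen on analytic perturbations~\cite{KV}, Lubinsky
showed that for a regular measure it suffices to have a positive continuous
factor near the point under study, in the bulk~\cite{Lu1} as well as at the
hard edge~\cite{Lu2}.  Findley~\cite{Fi} and Totik~\cite{To} proved bulk
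universality almost everywhere under a local Szeg\H{o} condition.  Eichinger,
Luki\'c and Woracek~\cite{ELW} characterized these limits by the tangent
measure at the point.  All of this work depends on the Christoffel--Darboux
kernel.

For $\beta\ne2$, the results known to us require a smooth weight.  Polynomial
potentials with $\beta=1,4$ were treated in~\cite{DG,DGKV}.  For general
$\beta$ the limiting processes were constructed by Valk\'o and
Vir\'ag~\cite{VV} and Killip and Stoiciu~\cite{KS} in the bulk, and by
Ram\'{\i}rez and Rider~\cite{RR} at the hard edge; see~\cite{HM} for the hard
edge of~\eqref{eq:jacobi}.  Bulk universality is known for potentials with
several derivatives~\cite{BEY1,BEY2,Sh,BFG,LSY}.  Very recently the bulk limit
has been characterized by loop equations~\cite{BH} and by its conditional
laws~\cite{As,CL}.  Chabredier and Lebl\'e~\cite{CL} point out that the latter
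characterization gives universality when combined with Peilen's local laws for
smooth potentials~\cite{Pe}.  At the hard edge, Rider and Waters~\cite{RW}
proved universality for $\beta\ge1$ and polynomial potentials $V$ such that
$V(x^2)$ is uniformly convex.  Kwak~\cite{Kw} has a quantitative version for
the same potentials which reaches $\beta<1$.

In this article we remove the restrictions on $\beta$ and on the weight
simultaneously.  The precise statement is theorem~\ref{thm:main}.  For a
regular measure $\mu$ on $[-1,1]$, for instance one whose density $w$ is
positive almost everywhere, it has the following consequences for every
$\beta>0$.
\begin{itemize}
\item If $\log w$ is integrable on a subinterval, then the local correlations
  at almost every point of that subinterval are those of the Gaussian
  $\beta$-ensemble.  The singular part of $\mu$ is arbitrary.  The same holds
  at any given point near which $d\mu=w\,dx$ and at which $w$ is positive and
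  continuous.
\item If $d\mu=(1-x)^ah(x)\,dx$ near $x=1$, with $h$ positive and continuous
  at $1$, then the local correlations at that edge are those
  of~\eqref{eq:jacobi}.
\end{itemize}
These statements appear to be new even for $\beta=1,4$.  The theorem also
covers varying weights, with no convexity assumption and no assumption on the
number of components of the spectrum.

The main difficulty is that a rough weight does not permit integration by
parts, so the loop equations are unavailable.  We show instead that in every
window around the point the levels nearly maximize the logarithmic energy
(lemma~\ref{lem:fekete}).  This is enough to control their Stieltjes transform
down to the scale of the level spacing.  It remains to prove that the
subsequential limits are unique, which we do by monotonicity at the edge and by
convexity in the bulk.

Several ingredients are borrowed.  The quadratic identity for the Stieltjes
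transform is the one underlying the loop equations (cf.~\cite{BMP}), and
conditioning on the exterior of a window is a device of~\cite{BEY1,Pe}.
Correlation functions were expressed as moments of a random entire function
in~\cite{AN}, and the conditional laws of the bulk limit were found
in~\cite{DHLM}.  The uniqueness statement in the bulk is a variant of those
in~\cite{As,CL}, and we claim no novelty for it.  We include a short proof
adapted to our hypotheses.  It uses the method of Fr\"ohlich and
Pfister~\cite{FP}, as does~\cite{CL}, and the convexity exploited
in~\cite{EHL,As}.

\section{Ensembles with a General Weight}\label{sec:ens}

Fix $\beta>0$, a positive Radon measure $\mu$ on $\bfR$ and a Borel function
$V:\bfR\to\bfR$.  Write $\Van(\bfx)=\prod_{j<k}(x_k-x_j)$.  We consider $R$
levels with joint law
\begin{equation}\label{eq:ens}
 P_R(\bfx)\,d\mu(x_1)\cdots d\mu(x_R),\qquad
 P_R(\bfx)=Z_R^{-1}|\Van(\bfx)|^\beta\prod_{j=1}^Re^{-\beta RV(x_j)/2},
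\end{equation}
assuming that $0<Z_R<\infty$ for large $R$.  The $n$-level correlation
function relative to $\mu$ is
\[
 I_R^{(n)}(x_1,\dots,x_n)=\frac{R!}{(R-n)!}\int P_R(\bfx)\,
 d\mu(x_{n+1})\cdots d\mu(x_R).
\]
For example, take one of the symmetric spaces of Jacobi type in~\cite{Du} and
multiply its volume element by a class function $\prod_jh(x_j)$.  The result is
of the form~\eqref{eq:ens}, with $V=0$ and $\mu$ equal to $h$ times a Jacobi
weight.

Two classical ensembles serve to name the limits.  In both cases the levels are
rescaled as indicated and regarded as a point process, with the vague topology.

\emph{Gaussian ensemble.}  Here $d\mu=dx$ and $V=x^2/2$.  The empirical measure
$R^{-1}\sum\delta_{x_j}$ tends in probability to the semicircle law, whose
density at $0$ is $1/\pi$~\cite{HP}.  The points $Rx_j/\pi$ converge in
law~\cite[Theorem~1]{VV}.  We call the limit $\Sine$; it has intensity one.

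\emph{Laguerre ensemble.}  Here $d\mu=x^a\,dx$ on $[0,\infty)$, with $a>-1$,
and $V=x$.  The empirical measure tends in probability to the Marchenko--Pastur
law, which gives $[0,r]$ a mass asymptotic to $(2/\pi)\sqrt r$ as
$r\to0$~\cite{HP}.  The points $(2R/\pi)^2x_j$ converge in
law~\cite[Theorem~1]{RR}.  We call the limit $\Bess$.  It is $4/\pi^2$ times
the spectrum of the operator $\mathfrak G_{\beta,a'}$ of~\cite{RR}, with
$a'=2(a+1)/\beta-1$.

\section{Universality of Local Correlations}\label{sec:univ}

We localize at a point $z_o\in\bfR$, in one of the two regimes of
table~\ref{tab}.  In the hard edge regime we assume that $\mu$ vanishes on some
interval $(z_o-\epsilon,z_o)$.  Right-hand edges are handled by reflection.

\begin{table}[htb]
\begin{tabular}{|l|c|c|l|c|}\hline
Regime&$\Lambda$&$\kappa$&Tangent measure $\lambda_a$ on $\Lambda$&Limit\\ \hline\hline
Bulk&$\bfR$&$1$&$d\xi$\quad($a=0$)&$\Sine$\\ \hline
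Hard edge&$[0,\infty)$&$1/2$&$(a+1)\xi^a\,d\xi$\quad($a>-1$)&$\Bess$\\ \hline
\end{tabular}
\caption{The two regimes.}\label{tab}
\end{table}

Put $J_L=[-L,L]\cap\Lambda$.  The magnifications of $\mu$ at $z_o$ are
\[
 \mu_r(B)=\frac{\mu(z_o+rB)}{\omega(r)},\qquad
 \omega(r)=\frac{\mu(z_o+J_r)}{|J_1|},
\]
so that $\mu_r(J_1)=|J_1|$.  Let $w_r$ be the density of the absolutely
continuous part of $\mu_r$.  We make three hypotheses.
\begin{itemize}
\item[(H1)] \emph{Level density.}  The empirical measure tends weakly in
  probability to a probability measure $\sigma$.  For some $c>0$ we have
  $\sigma([z_o,z_o+r])\sim cr^\kappa$ as $r\to0$.  In the bulk we also have
  $\sigma([z_o-r,z_o])\sim cr$.
\item[(H2)] \emph{External field.}  For some $\alpha\in(0,\frac12]$ and
  $v\in\bfR$, with $v=0$ at the edge,
  \[
   V(z_o+t)=V(z_o)+vt+O(|t|^{\kappa+\alpha})\qquad(t\to0,\ t\in\Lambda).
  \]
\item[(H3)] \emph{Szeg\H{o} condition.}
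  $\limsup_{r\to0}\int_{J_1}\log^-w_r(t)\,dt<\infty$, where
  $\log^-=\max(0,-\log)$.
\end{itemize}
The local variables $\xi_j$ are defined by
\begin{equation}\label{eq:local}
 x_j=z_o+r_R\,\xi_j,\qquad r_R=(cR)^{-1/\kappa}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $\beta>0$ and assume \textup{(H1)--(H3)}.  Let $a=0$ in the bulk, and let
$a>-1$ at the hard edge.  The following are equivalent:
\begin{enumerate}
\item $\mu_r\to\lambda_a$ vaguely as $r\to0$.
\item As $R\to\infty$, the point process $\sum_j\delta_{\xi_j}$ converges in
  law to $\Sine$ in the bulk, or to $\Bess$ at the hard edge.
\end{enumerate}
When they hold, for every $n\ge1$ the limit
\begin{equation}\label{eq:main}
 \lim_{R\to\infty}\omega(r_R)^n\,I_R^{(n)}(z_o+r_R\xi_1,\dots,z_o+r_R\xi_n)
\end{equation}
exists uniformly on compact subsets of $\Lambda^n$.  It is continuous, and it
is the $n$-level correlation function of the limiting process relative to
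$\lambda_a$.  In particular it depends only on the regime, $\beta$, $a$ and $n$.
\end{theorem}

Suppose now that $\mu$ is finite and its support $S$ is a finite union of
compact nondegenerate intervals.  Then $\mu$ is \emph{regular} in the sense of
Stahl and Totik if and only if $\max_S|P|\le e^{o(R)}\|P\|_{L^2(\mu)}$
uniformly over polynomials of degree less than $R$.  This is the case whenever
the density $w$ of the absolutely continuous part is positive almost everywhere
on $S$~\cite[Chapters~3 and~4]{ST}.

\begin{corollary}\label{cor}
Let $\mu$ be regular on $S$, let $V=0$ and $\beta>0$.  Then \textup{(H1)} holds
at every point of $S$, with $\sigma$ the equilibrium measure of $S$.
Statement~\textup{(2)} and the limit~\eqref{eq:main} hold:
\begin{itemize}
\item in the bulk, at almost every point of any interval on which $\log w$ is
  integrable;
\item in the bulk, at every interior point $z_o$ near which $d\mu=h\,dx$, with
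  $h$ positive and continuous at $z_o$;
\item at every endpoint $z_o$ near which $d\mu=|x-z_o|^ah\,dx$ on $S$, with
  $a>-1$ and $h$ positive and continuous at $z_o$.
\end{itemize}
\end{corollary}

\begin{rem}
For $S=[-1,1]$ we have $c=1/(\pi\sqrt{1-z_o^2})$ in the bulk and $c=\sqrt2/\pi$
at the edges.  The substitution $x=\cos(\pi\zeta/R)$ used in~\cite{Du} at the
edge corresponds to $\xi\sim\zeta^2$.  Since~\eqref{eq:jacobi} is among the
ensembles covered, for $\beta=1,2,4$ the limits~\eqref{eq:main} are, up to the
change of variables and of reference measure, the determinants and quaternion
determinants of the Sine and Bessel kernels.
\end{rem}

\begin{rem}
For the usual ensembles with continuous confining $V$, the convergence in (H1)
is classical and $\sigma$ is the weighted equilibrium measure~\cite{HP}.  Only
the behavior of $\sigma$ and $V$ at the single point $z_o$ then needs checking.
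A potential of class $C^{1,\alpha}$ near $z_o$ is smooth enough in the bulk.  A
H\"older exponent greater than $\frac12$ is enough at the hard edge.
\end{rem}

\begin{rem}
For $\beta=2$ and $V=0$ the results of~\cite{ELW} need neither (H1) nor (H3),
the scale being defined through the Christoffel function.  We do not improve on
them, and we do not know whether (H3) can be dropped for other $\beta$.
\end{rem}

\section{Proofs}\label{sec:proofs}

Throughout, $R$ is large, and $C$ denotes a constant that does not depend on
$R$ or on the scales $K,L$.

\subsection{Preliminary results and formulas}

We quote two inequalities.

\begin{proposition}[Holley--Preston; {\cite[Theorem~2.2]{KR}}]\label{prop:holley}
Let $\rho,\rho'$ be probability densities on $\bfR^n$ such that
$\rho(u)\rho'(v)\le\rho(u\wedge v)\rho'(u\vee v)$ for all $u,v$, where the
minimum and maximum are taken coordinatewise.  Then $\int f\rho\le\int f\rho'$
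for every bounded coordinatewise increasing $f$.
\end{proposition}

\begin{proposition}[Pr\'ekopa--Leindler]\label{prop:PL}
If $f_0,f_1,f\ge0$ are integrable on $\bfR^n$ and
$f(\frac{u+v}2)^2\ge f_0(u)f_1(v)$ for all $u,v$, then
$(\int f)^2\ge\int f_0\int f_1$.
\end{proposition}

Call a function \emph{elementary} if it has the form
\[
 E(z)=e^{-b(z-i)}\prod_j\frac{z-x_j}{i-x_j},
\]
with $b$ real and finitely many real $x_j$.  Let $\CE$ be the closure of the
set of these functions under locally uniform convergence.  By Hurwitz's theorem
the zeros $x_j$ of $E\in\CE$ are real, and their counting measure depends
continuously on $E$.  We put
\[
 s(z)=s_E(z)=-E'(z)/E(z),\qquad N_L=L\,|s(iL)|.
\]
For elementary $E$ we have $s(z)=b+\sum_j(x_j-z)^{-1}$.  In general $s$ is a
Herglotz function, and
\begin{equation}\label{eq:herglotz}
 s(z)=B+\gamma z+\sum_j\Bigl(\frac1{x_j-z}-\frac{x_j}{1+x_j^2}\Bigr),
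 \qquad B\in\bfR,\quad\gamma\ge0.
\end{equation}

\begin{lemma}\label{lem:elem}
For $E\in\CE$ and $L>0$:
\begin{itemize}
\item[(a)] $\sum_jL^2/(L^2+x_j^2)\le N_L$, so that $[-L,L]$ contains at most
  $2N_L$ zeros;
\item[(b)] $|s(iy)|\le C_K|s(iL)|$ for $L/K\le y\le KL$;
\item[(c)] $\log|E(z)/E(iL)|\le C(1+|z|^2/L^2)N_L$ for all complex $z$;
\item[(d)] $|J_L|^{-1}\int_{J_L}\log|E(t)/E(iL)|\,dt\ge-CN_L$.
\end{itemize}
\end{lemma}

By scaling, continuity and Fatou's lemma we may take $L=1$ and $E$ elementary.
Then $\Im s(i)=\sum(1+x_j^2)^{-1}$, which gives~(a).  Part~(b) follows from
$|s(iy)-s(i)|\le|y-1|\sum|x_j-iy|^{-1}|x_j-i|^{-1}$.  Next,
\[
 \log|E(z)|=-\Re z\,\Re s(i)+\sum_j\ell(z,x_j),
\]
where
\[
 \ell(z,x)=\frac12\log\Bigl(1+\frac{|z|^2-1-2x\Re z}{1+x^2}\Bigr)
 +\frac{x\Re z}{1+x^2}.
\]
Since $\log(1+u)\le u$, we have $\ell(z,x)\le|z|^2/(1+x^2)$, whence~(c).
Finally $\int_{-1}^1|\ell(t,x)|\,dt\le C/(1+x^2)$.  This holds by Taylor's
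formula for $|x|\ge4$, and by integrability of the logarithm for $|x|\le4$.
This proves~(d).

By~(c) and Montel's theorem, the sets $\{E\in\CE:|s_E(i)|\le T\}$ are compact.

For smooth $\psi$ let $\psi[x,y]=(\psi(x)-\psi(y))/(x-y)$, with
$\psi[x,x]=\psi'(x)$.  For elementary $E$ set
\[
 A(\psi)=\sum_{j,k}\psi[x_j,x_k]-2b\sum_j\psi(x_j),\qquad
 q(\psi)=\sum_{j,k}\psi[x_j,x_k]^2.
\]
Call $\psi$ \emph{$L$-admissible} if it is real, supported in $[-L,L]$,
satisfies $|\psi'|\le1$ and, in the edge regime, vanishes at $0$.  For such
$\psi$ we have $|\psi[x,y]|\le CL/(L+|x|+|y|)$, and $\psi[x,y]=0$ unless $x$ or
$y$ lies in $[-L,L]$.  Hence lemma~\ref{lem:elem}(a) gives
\begin{equation}\label{eq:q}
 q(\psi)\le CN_L^2,\qquad\sum_j|\psi'(x_j)|\le2N_L.
\end{equation}

The quantity that we shall control is
\[
 F(z)=z^{2-2\kappa}s(z)^2,\qquad\text{for which }|F(iL)|=N_L^2/L^{2\kappa}.
\]
Let $\psi_z(x)=1/(x-z)$ in the bulk.  At the edge, where we shall always have
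$b=0$, let $\psi_z(x)=x/(x-z)$.  A direct computation gives
$A(\psi_z)=b^2-F(z)$.  Consequently
\begin{equation}\label{eq:loop}
 F(z')-F(z)=A(\phi),\qquad\phi=\psi_z-\psi_{z'}.
\end{equation}
If $z,z'$ are purely imaginary with moduli in $[L,2L]$, then
$|\phi(x)|\le CL(L+|x|)^{-2\kappa}$ and $|\phi'(x)|\le CL(L+|x|)^{-2\kappa-1}$.
At the edge we also have $\phi(0)=0$.

Fix a smooth $\chi$ supported in $[-1,1]$ and equal to $1$ on
$[-\frac12,\frac12]$, and write $\chi_K(x)=\chi(x/K)$.  We decompose $\phi$
into the pieces
\begin{equation}\label{eq:pieces}
 \phi_L=\phi\chi_L,\qquad\phi_K=\phi\,(\chi_K-\chi_{K/2})\quad(K=2L,4L,\dots).
\end{equation}
The real and imaginary parts of $\phi_K$ are $CLK^{-2\kappa-1}$ times
$K$-admissible functions.

\subsection{Asymptotics of the Stieltjes Transform}\label{sec:locallaw}

In the variables~\eqref{eq:local} the law of the levels is proportional to
\begin{equation}\label{eq:micro}
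 |\Van(\bfxi)|^\beta\prod_je^{-\beta b\xi_j}e^{-W_R(\xi_j)}\,d\mu_{r_R}(\xi_j).
\end{equation}
Here $b=v/(2c)$ and
$W_R(\xi)=\frac{\beta R}2[V(z_o+r_R\xi)-V(z_o)-vr_R\xi]$.  By (H2),
\begin{equation}\label{eq:W}
 |W_R|\le CL^\kappa(r_RL)^\alpha\quad\text{on $J_L$, provided }r_RL\le r_0.
\end{equation}
We take $r_0$ so small that the integrals in (H3) are bounded for $r\le r_0$.
At the edge we also take $r_0<\epsilon$, so that there are no levels in
$[-r_0/r_R,0)$.  Let $E_R$ be the elementary function with this $b$ and with
zeros $\xi_j$.  In this subsection $s,N_L,F,A$ all refer to $E_R$.

Let $1\le L\le r_0/r_R$, and suppose that $J_L$ contains $k$ levels.  Let $G$
be the elementary function obtained from $E_R$ by deleting these zeros.  On the
simplex $\{y_1\le\dots\le y_k\}\subset J_L^k$ consider the function
\[
 H(y)=\log\Van(y)+\sum_{j=1}^k\log|G(y_j)|.
\]
It is concave, since $G$ has no zeros in $J_L$.  We define the \emph{defect}
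$D_L\ge0$ to be $\max H$ minus the value of $H$ at the actual levels.  If $k=0$
we put $D_L=0$.

\begin{lemma}\label{lem:fekete}
There is a constant $C_1$ such that, for all $0<\varepsilon<1$,
\[
 \EE\exp\Bigl(\beta D_L-C_1\bigl[\varepsilon N_L^2+\varepsilon^{-1}N_L
 +N_LL^\kappa(r_RL)^\alpha\bigr]\Bigr)\le1.
\]
\end{lemma}

We condition on $k\ge1$ and on the levels outside $J_L$.  Put
$N'=L|s_G(iL)|$, and let $W^*$ be the bound in~\eqref{eq:W}.  Then $k\le2N_L$
and $N'\le N_L+k\le3N_L$.  Rescale $J_L$ to $J=J_1$ and renormalize $G$ so that
$G(i)=1$.  This changes $H$ only by a constant.  With $r=r_RL$, the conditional
law on the simplex is
\[
 Z^{-1}e^{\beta H(y)-\sum W(y_j)}\,d\mu_r^k(y),\qquad|W|\le W^*.
\]
It does not charge ties, and the set $\{y_1<\dots<y_k\}$ has $\mu_r^k$-measure
at most $|J|^k/k!$.  Therefore the conditional expectation of $e^{\beta D_L}$
is at most
\begin{equation}\label{eq:upper}
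 Z^{-1}e^{\beta\max H+kW^*}|J|^k/k!.
\end{equation}

To bound $Z$ from below, let $y^*$ maximize $H$.  Cut $J$ into $k$ equal
intervals, and let $u_1,\dots,u_k$ be independent, with $u_j$ uniform on the
$j$th interval.  Set
\[
 y=(1-\varepsilon)y^*+\varepsilon u.
\]
Then $y_j$ is uniform on a subinterval of $J$ of length $\varepsilon|J|/k$.
These subintervals are in increasing order and have disjoint interiors.
Writing $\langle\cdot\rangle$ for the average over $u$, we get from (H3)
\[
 \sum_j\langle\log^-w_r(y_j)\rangle\le\frac k{\varepsilon|J|}\int_J\log^-w_r
 \le\frac{Ck}\varepsilon.
\]
Restrict the integral defining $Z$ to the product of these subintervals, and
discard the singular part of $\mu_r$.  Jensen's inequality and the concavity of
$H$ give
\[
 Z\ge\Bigl(\frac{\varepsilon|J|}k\Bigr)^k
 \exp\Bigl(\beta(1-\varepsilon)\max H+\beta\varepsilon\langle H(u)\rangle
 -kW^*-\frac{Ck}\varepsilon\Bigr).
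\]
By lemma~\ref{lem:elem}(c), $\max H\le C(k^2+kN')$.  By
lemma~\ref{lem:elem}(d), $\sum_j\langle\log|G(u_j)|\rangle\ge-CkN'$.  Since
$\log(|t-t'|/2)\le0$ on $J^2$, we also have
\[
 \langle\log\Van(u)\rangle\ge\frac{k^2}{2|J|^2}\iint_{J^2}\log\frac{|t-t'|}2\,dt\,dt'
 \ge-Ck^2.
\]
Using $k^k/k!\le e^k$ and $\log(1/\varepsilon)\le1/\varepsilon$, we conclude
that~\eqref{eq:upper} is at most
\[
 \exp C\bigl[\varepsilon(k^2+kN')+k/\varepsilon+kW^*\bigr].
\]
This quantity is fixed by the conditioning, and $k,N'\le3N_L$.  The lemma
follows.

A small defect forces the first variation of the energy to be small.

\begin{lemma}\label{lem:var}
If $\psi$ is $L$-admissible and $0<t\le\frac12$, then
\[
 |A(\psi)|\le2D_L/t+CtN_L^2+2N_L.
\]
\end{lemma}

Indeed, the maps $x\mapsto x\pm t\psi(x)$ are increasing bijections of $J_L$,
and they fix the other levels.  Applying them changes $H$ by
\[
 \sum_{j<l}\log(1\pm t\psi[\xi_j,\xi_l])\mp tb\sum_j\psi(\xi_j)
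 \ge\pm\frac t2\Bigl(A(\psi)-\sum_j\psi'(\xi_j)\Bigr)-t^2q(\psi).
\]
The change cannot exceed $D_L$.  Now use~\eqref{eq:q}.

\begin{proposition}\label{prop:locallaw}
There are constants $L_0,r_0,C$ and random variables $Y_R\ge0$, with
$\EE e^{Y_R}\le3$, such that $|s(i)|^2\le C(1+Y_R)$ and
\begin{equation}\label{eq:locallaw}
 |F(iy)-F(\pm iy')|\le C(1+Y_R)\bigl(y^{-\kappa/4}+(r_Ry')^{\alpha/2}\bigr)
\end{equation}
whenever $L_0\le y\le y'\le r_0/(2r_R)$.
\end{proposition}

Let $L_0$ be a power of two.  Let $\CD$ be the set of powers of two in
$[L_0,r_0/r_R]$, and let $L_*=\max\CD$.  Put
\[
 \delta_L=L^{-\kappa/4}+(r_RL)^{\alpha/2}.
\]
Then $\sum_\CD\delta_L\le C(L_0^{-\kappa/4}+r_0^{\alpha/2})$, which we can make
as small as we please.  In this proof the constants $C$ do not depend on $L_0$
or $r_0$, whereas $C_0$ may.  Let
\[
 M=\max\Bigl(1,\max_{L\in\CD}N_L/L^\kappa\Bigr)<\infty.
\]
Apply lemma~\ref{lem:fekete} with $\varepsilon=L^{-\kappa/2}$.  The bracket
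there, which we call $e_L$, is at most $2M^2L^{2\kappa}\delta_L^2$.  Define
\[
 Y=Y_R=\log\Bigl(1+\sum_{L\in\CD}L^{-1}e^{\beta D_L-C_1e_L}\Bigr),
\]
so that $\EE e^Y\le3$.  Since $L^{2\kappa}\delta_L^2\ge L^{3/4}$, we have
\[
 \beta D_L\le C_1e_L+Y+\log L\le C(M^2+Y)L^{2\kappa}\delta_L^2.
\]
Lemma~\ref{lem:var} with $t=\delta_L$ now gives
\begin{equation}\label{eq:Abound}
 |A(\psi)|\le C(M^2+Y)L^{2\kappa}\delta_L
 \qquad(L\in\CD,\ \psi\text{ $L$-admissible}).
\end{equation}

Let $L\in\CD$, and let $z,z'$ be purely imaginary with moduli in $[L,2L]$.
In~\eqref{eq:loop} write
\[
 \phi=\sum_{L\le K\le L_*}\phi_K+\phi\,(1-\chi_{L_*}).
\]
The last term is bounded by $CLL_*^{-2\kappa}$, and its derivative by
$CLL_*^{-2\kappa-1}$.  There are $R\le C_0L_*^\kappa$ levels in all, and $b=0$
at the edge.  Hence this term contributes at most $C_0L/L_*$ to $A(\phi)$.  To
the other terms we apply~\eqref{eq:Abound}, noting that
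$\delta_K\le(K/L)^{1/4}\delta_L$ for $K\ge L$.  The result is
\begin{equation}\label{eq:step}
 |F(z)-F(z')|\le C(M^2+Y)\delta_L+C_0L/L_*.
\end{equation}
The trivial bound $|s(iL_*)|\le|b|+R/L_*$ gives $|F(iL_*)|\le C_0$.  Summing
\eqref{eq:step} over the scales, and recalling that
$|F(iL)|=N_L^2/L^{2\kappa}$, we obtain
\[
 M^2\le C_0+C(M^2+Y)\sum_{L\in\CD}\delta_L.
\]
We now fix $L_0$ and $r_0$ so that $C\sum\delta_L\le\frac12$.  Then
$M^2\le C_0(1+Y)$, and the bound on $s(i)$ follows from
lemma~\ref{lem:elem}(b).  Since $L/L_*\le C_0\delta_L$, summing~\eqref{eq:step}
over the scales between $y$ and $y'$ gives~\eqref{eq:locallaw}.  This proves
the proposition.

Hypothesis (H1) determines $F$ at the top scale.

\begin{lemma}\label{lem:macro}
For fixed $\eta>0$, the variable $F(i\eta/r_R)$ tends in probability to a
constant $F_\eta$.  Moreover $F_\eta\to-(\kappa\pi)^2$ as $\eta\to0$.
\end{lemma}

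Let $s_\sigma(\eta)=\int(x-z_o-i\eta)^{-1}d\sigma(x)$.  By (H1) the limit
exists.  It equals $(b+s_\sigma(\eta)/c)^2$ in the bulk and
$i\eta\,s_\sigma(\eta)^2/c^2$ at the edge.

At the edge, (H1) and an integration by parts give
\[
 \sqrt\eta\,s_\sigma(\eta)\to c\int_0^\infty\frac{du}{u^2-i}=\frac{c\pi}2e^{i\pi/4},
\]
so that $F_\eta\to-\pi^2/4$.  In the bulk, (H1) gives
$\Im s_\sigma(\eta)\to\pi c$.  Take $y=y'=\eta/r_R$ and the minus sign
in~\eqref{eq:locallaw}.  Since $\PP(Y_R\le2)>\frac12$, we find that
$|\Im F_\eta|\le C\eta^{\alpha/2}$ for small $\eta$.  Hence
$\Re(b+s_\sigma(\eta)/c)\to0$, and $F_\eta\to-\pi^2$.

\subsection{Asymptotics of the Correlation Functions}

For $G\in\CE$ and $\bfx\in\bfR^n$ put
$G_\bfx(z)=G(z)\prod_j(z-x_j)/(i-x_j)$.  By a \emph{limit state} we mean a
random $E\in\CE$, together with a nonzero Radon measure $\lambda$ on $\Lambda$
and finite measures $Q_n$ ($n\ge1$) on $\CE$, having the following two
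properties.
\begin{itemize}
\item[(L1)] We have $\int e^{T|s_G(i)|}dQ_n(G)<\infty$ for all $T$.  For all
  Borel $f\ge0$,
  \begin{equation}\label{eq:campbell}
   \EE\sum_\bfx f(\bfx,E)=\iint f(\bfx,G_\bfx)\,|\Van(\bfx)|^\beta
   \prod_{j=1}^n|G(x_j)|^\beta\,d\lambda^n(\bfx)\,dQ_n(G).
  \end{equation}
  The sum is over ordered $n$-tuples of zeros of $E$ with distinct indices.
\item[(L2)] Almost surely $F(iy)\to-(\kappa\pi)^2$ as $y\to\infty$.  The
  variable $M=1+\sup_{L\ge1}N_L/L^\kappa$ has finite moments of all orders.
\end{itemize}

\begin{proposition}\label{prop:compact}
Assume \textup{(H1)--(H3)}.  Every sequence of values of $R$ tending to
infinity has a subsequence along which $\mu_{r_R}\to\lambda$ vaguely and
$E_R\to E$ in law, for some limit state.  Along this subsequence the expression
in~\eqref{eq:main} converges, uniformly on compact subsets of $\Lambda^n$, to
the continuous function
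\begin{equation}\label{eq:corr}
 |\Van(\bfxi)|^\beta\int\prod_{j=1}^n|G(\xi_j)|^\beta\,dQ_n(G).
\end{equation}
\end{proposition}

By (H3) and Jensen's inequality, $\mu_r(J_{1/2})\ge1/C$ for small $r$.  Thus
$\omega(r)\le C\omega(r/2)$, and the measures $\mu_r$ are uniformly bounded on
compact sets as $r\to0$.  We may therefore assume that $\mu_{r_R}\to\lambda$,
and $\lambda(J_1)\ge|J_1|$.  By~\eqref{eq:W}, the measures
$\lambda^R=e^{-W_R}\mu_{r_R}$ also tend to $\lambda$.

Proposition~\ref{prop:locallaw} shows that $(E_R,Y_R)$ is tight, so we may
assume that it converges in law to some $(E,Y)$.  Then $\EE e^Y\le3$.  Take
$y'=\eta/r_R$ in~\eqref{eq:locallaw}, let $R\to\infty$, and then let
$\eta\to0$.  By lemma~\ref{lem:macro}, almost surely
\[
 |F(iy)+(\kappa\pi)^2|\le C(1+Y)y^{-\kappa/4}\qquad(y\ge L_0).
\]
Together with lemma~\ref{lem:elem}(b), this gives (L2).

For finite $R$, separate the first $n$ variables in~\eqref{eq:micro}.  The
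factors coupling them to the others, together with their factors
$e^{-\beta b\xi_j}$, are $\prod_{j\le n}|G(\xi_j)|^\beta$ times a function of
the others.  Here $G$ is the elementary function with parameter $b$ and zeros
$\xi_{n+1},\dots,\xi_R$.  Pushing forward the remaining factors to $\CE$, we
obtain a measure $Q_n^R$ such that~\eqref{eq:campbell} holds for
$E_R,\lambda^R,Q_n^R$, and
\begin{equation}\label{eq:corrR}
 \omega(r_R)^nI_R^{(n)}(z_o+r_R\bfxi)=e^{-\sum W_R(\xi_j)}|\Van(\bfxi)|^\beta
 \int\prod_j|G(\xi_j)|^\beta\,dQ_n^R(G).
\end{equation}

Apply~\eqref{eq:campbell} with $f=\mathbf 1_{J_1^n}(\bfx)\,e^{T|s_E(i)|}$.  The
left side is at most $\EE(2|s(i)|)^ne^{T|s(i)|}$.  This is bounded uniformly in
$R$, because $|s(i)|^2\le C(1+Y_R)$.  On the right side we have
$|s_{G_\bfx}(i)|\ge|s_G(i)|-n$.  Jensen's inequality, (H3) and
lemma~\ref{lem:elem}(d) give
\[
 \int_{J_1^n}|\Van(\bfx)|^\beta\prod_j|G(x_j)|^\beta\,d(\lambda^R)^n
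 \ge C_n^{-1}e^{-C_n|s_G(i)|}.
\]
Since $T$ is arbitrary, it follows that
\begin{equation}\label{eq:Qmom}
 \sup_R\int e^{T|s_G(i)|}\,dQ_n^R(G)<\infty\qquad\text{for all }n,T.
\end{equation}
So the measures $Q_n^R$ are bounded and tight.  By a diagonal argument we may
assume that $Q_n^R\to Q_n$ weakly for every $n$.

The function $\prod_j|G(\xi_j)|^\beta$ is jointly continuous in $(\bfxi,G)$.
For bounded $\bfxi$ it is at most $e^{C|s_G(i)|}$, by lemma~\ref{lem:elem}(c).
Hence~\eqref{eq:Qmom} lets us pass to the limit in~\eqref{eq:corrR} along any
convergent sequence of points $\bfxi\in\Lambda^n$.  This is the asserted
uniform convergence.  The same bounds let us pass to the limit
in~\eqref{eq:campbell} when $f$ is bounded, continuous and compactly supported
in $\bfx$.  Such functions determine the two measures being compared, so (L1)
holds.  This proves the proposition.

\begin{lemma}\label{lem:structure}
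In a limit state, almost surely, the number of zeros in $(0,L]$ is asymptotic
to $L^\kappa$.  In the bulk the same holds for $[-L,0]$.  Moreover
\begin{equation}\label{eq:product}
 s(z)=\lim_{L\to\infty}\sum_{|x_j|\le L}\frac1{x_j-z},\qquad
 E(z)=\lim_{L\to\infty}\prod_{|x_j|\le L}\frac{z-x_j}{i-x_j}.
\end{equation}
In particular $E$ is determined by its zeros.
\end{lemma}

By (L2), the Herglotz functions $L^{1-\kappa}s(Lz)$ converge on the positive
imaginary axis, hence throughout the upper half-plane.  The limit is $i\pi$ in
the bulk and $\pi/(2\sqrt{-z})$ at the edge.  Their representing measures
$L^{-\kappa}\sum\delta_{x_j/L}$ therefore converge vaguely to
$\kappa|t|^{\kappa-1}dt$ on $\Lambda$.  This gives the counts.  Also $\gamma=0$
in~\eqref{eq:herglotz}, since $s(iy)=o(y)$.

At the edge the zeros lie in $\Lambda$ by~\eqref{eq:campbell}, and
$\sum(1+x_j)^{-1}<\infty$.  So $s(z)-\sum(x_j-z)^{-1}$ is a constant, which
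vanishes because $s(iy)\to0$.  In the bulk, the real part
of~\eqref{eq:herglotz} at $z=iL$ gives
\[
 B-\sum_{|x_j|\le L}\frac{x_j}{1+x_j^2}
 =\Re s(iL)+\frac1L\sum_j\vartheta(x_j/L)+O\Bigl(\sum_{|x_j|>L}|x_j|^{-3}\Bigr).
\]
Here $\vartheta(t)=-t/(1+t^2)$ for $|t|\le1$, and $\vartheta(t)=1/(t+t^3)$ for
$|t|>1$.  The right side tends to $\int\vartheta=0$.  This proves the first
formula in~\eqref{eq:product}, and the second follows by integration.

Suppose now that $\lambda=\lambda_a$.  By~\eqref{eq:campbell}, the zeros are
almost surely simple and nonzero.  We number them increasingly, with $x_1$ the
least positive one.  Thus $x_j\sim j^2$ at the edge, and $x_j\sim j$ as
$j\to\pm\infty$ in the bulk.  In the latter case the cutoff $|x_j|\le L$
in~\eqref{eq:product} may be replaced by $|j|\le L$, or translated by a
constant, since this affects $o(L)$ terms of size $O(1/L)$.  All sums and
products over the zeros are understood as such symmetric limits.

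We use~\eqref{eq:campbell} through two conditional laws.  In each of them the
free zeros have conditional density proportional to
\begin{equation}\label{eq:DLR}
 |\Van(\bfx)|^\beta\prod_j|G(x_j)|^\beta\,d\lambda_a(x_j),
\end{equation}
where $G$ is the product~\eqref{eq:product} over the remaining zeros.
\begin{itemize}
\item[(C1)] The free zeros are those in a compact interval $J$, and we
  condition on their number and on the zeros outside $J$.
\item[(C2)] The free zeros are $x_1,\dots,x_n$, and we condition on all the
  others.  The domain is $0<x_1<\dots<x_n<x_{n+1}$.
\end{itemize}
To obtain (C1), include in $f$ the indicator that $\bfx\in J^n$ and $G$ has no
zero in $J$.  To obtain (C2), include the indicator that $0<x_1<\dots<x_n$ and
$G$ has no zero in $(0,x_n]$.

\subsection{Uniqueness at the Hard Edge}

\begin{proposition}\label{prop:edge}
At the hard edge, the zeros of any two limit states with $\lambda=\lambda_a$
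have the same law.
\end{proposition}

Let $(x_j)$ and $(x_j')$ be the two sequences of zeros, taken independent.  Fix
$\theta>1$ and put $y_j=\theta x_j'$.  Since $x_j\sim x_j'\sim j^2$, the event
\[
 B_n=\{x_j\le y_j\text{ for all }j>n\}
\]
has probability tending to one.  Condition on all $x_j,y_j$ with $j>n$.  By
(C2), the density $\rho(u)$ of $(x_1,\dots,x_n)$ is proportional to
\[
 \prod_{k<l\le n}(u_l-u_k)^\beta\prod_{k\le n}\Bigl(u_k^a\prod_{j>n}(1-u_k/x_j)^\beta\Bigr)
 \quad\text{on }0<u_1<\dots<u_n<x_{n+1}.
\]
This form is preserved by dilations.  So the density $\rho'$ of
$(y_1,\dots,y_n)$ is given by the same formula with $y_j$ in place of $x_j$.

For real numbers $u_k<u_l$ and $v_k<v_l$ we have
\begin{equation}\label{eq:tp2}
 (u_l-u_k)(v_l-v_k)\le(u_l\wedge v_l-u_k\wedge v_k)(u_l\vee v_l-u_k\vee v_k).
\end{equation}
Indeed, the two sides are equal unless, up to exchanging $u$ and $v$, we have
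$u_k\le v_k<v_l\le u_l$.  In that case the right side exceeds the left by
$(v_k-u_k)(u_l-v_l)$.

Take $u,v$ with $\rho(u)\rho'(v)>0$, and extend them by $u_j=x_j$ and $v_j=y_j$
for $j>n$.  On $B_n$ the sequences $u\wedge v$ and $u\vee v$ are increasing and
have tails $(x_j)$ and $(y_j)$, respectively.  Applying~\eqref{eq:tp2} to every
pair $k<l$ with $k\le n$ gives
$\rho(u)\rho'(v)\le\rho(u\wedge v)\rho'(u\vee v)$.

Let $f$ be a continuous increasing function of finitely many coordinates, with
values in $[0,1]$.  For large $n$, proposition~\ref{prop:holley} gives
\[
 \EE f(x)\le\EE f(\theta x')+1-\PP(B_n).
\]
Let $n\to\infty$ and then $\theta\to1$.  By symmetry $\EE f(x)=\EE f(x')$, and
such functions $f$ determine the law.

\subsection{Uniqueness in the Bulk}

In this subsection we consider bulk limit states for which $\lambda$ is
Lebesgue measure.  Let $X$ be the process of zeros.  The quantities $A(\psi)$,
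with $b=0$, and $q(\psi)$ make sense for compactly supported $\psi$,
and~\eqref{eq:q} still holds.  For such $\psi$ with $|\psi'|\le\frac12$ put
\[
 \Theta(\psi)=\beta\sum_{j<k}\log(1+\psi[x_j,x_k])+\sum_j\log(1+\psi'(x_j)).
\]
Make the change of variables $x\mapsto x+\psi(x)$ in (C1), on an interval
containing the support of $\psi$.  For bounded measurable $f$ this gives
\begin{equation}\label{eq:cov}
 \EE\bigl[f((\mathrm{id}+\psi)X)\,e^{\Theta(\psi)}\bigr]=\EE f(X).
\end{equation}
In particular $\EE e^{\Theta(\psi)}=1$.

\begin{lemma}\label{lem:stat}
The process $X$ is stationary.
\end{lemma}

Fix $\tau\in\bfR$.  For large $m$ let
$\psi=(\tau/m)\sum_{l=m+1}^{2m}\chi_{2^l}$, which equals $\tau$ on
$[-2^m,2^m]$.  The quotient $\chi_K[x,y]$ is $O(1/\max(|x|,|y|))$.  It vanishes
unless $\min(|x|,|y|)\le K$ and $\max(|x|,|y|)\ge K/2$.  For $2\le K\le K'$,
lemma~\ref{lem:elem}(a) therefore gives
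\[
 \sum_{j,k}|\chi_K[x_j,x_k]\,\chi_{K'}[x_j,x_k]|
 \le C\,\#\{|x_j|\le K\}\sum_{|x_k|\ge K'/2}x_k^{-2}\le CM^2\frac K{K'}.
\]
Hence $q(\psi)\le CM^2\tau^2/m$.  Write $\Theta_\pm=\Theta(\pm\psi)$.  Then
$\Theta_++\Theta_-\ge-Cq(\psi)$, so that
\[
 \sum_\pm\EE(e^{\Theta_\pm/2}-1)^2=4-2\sum_\pm\EE e^{\Theta_\pm/2}
 \le4-4\,\EE e^{-Cq(\psi)}\to0
\]
as $m\to\infty$.  Thus $e^{\Theta_+}\to1$ in $L^1$.  If $f$ depends only on the
points in a bounded set, \eqref{eq:cov} now gives $\EE f(X+\tau)=\EE f(X)$.

\begin{lemma}\label{lem:rigid}
Let $\mathcal N(t)$ be the number of zeros in $(0,t]$.  For every $p\ge1$ and
$t\ge2$ we have $\|\mathcal N(t)-t\|_p\le C_p\log t$.  Consequently $X$ has
intensity one, and almost surely $x_j=j+O((1+|j|)^{1/4})$.
\end{lemma}

Let $\psi$ be $K$-admissible, with $K\ge2$.  By~\eqref{eq:q},
\[
 \Theta(\pm\psi/K)\ge\pm\frac\beta{2K}A(\psi)-CM^2.
\]
Since $\EE e^\Theta=1$, the positive part of $\Theta$ has an exponential tail.
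Hence $\|A(\psi)\|_p\le C_pK$.

Take $z=iL$ and $z'=2iL$ in~\eqref{eq:loop}.  We claim that
$F(z')-F(z)=\sum_KA(\phi_K)$, with the pieces~\eqref{eq:pieces}.  This holds
for the finite configurations $\{|x_j|\le T\}$.  For $|x|\le K$, the sums
$\sum_{2K<|x_j|\le T}(x-x_j)^{-1}$ are bounded uniformly in $K$ and $T$, by
lemma~\ref{lem:structure}.  So the $K$th term is $O(L/K)$, with a random
constant independent of $T$, and the claim follows by dominated convergence.

Therefore
\[
 \|F(iL)-F(2iL)\|_p\le C_p\sum_KLK^{-3}K\le C_p/L\qquad(L\ge2).
\]
Sum this over $L,2L,4L,\dots$ and use (L2).  We get
$\|s(iL)^2+\pi^2\|_p\le C_p/L$.  Since $|s+i\pi|\ge\pi$, stationarity
and~\eqref{eq:product} give
\[
 \|s(u+iy)-i\pi\|_p\le C_p/y\qquad(u\in\bfR,\ y\ge1),
\]
the range $1\le y\le2$ being covered by the moments of $M$.  Apply Cauchy's
theorem to $s-i\pi$ on the rectangle with vertices $i$, $t+i$, $t+it$, $it$.
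It shows that $\int_0^t\Im s(u+i)\,du-\pi t$ has $L^p$ norm at most
$C_p\log t$.  On the other hand,
\[
 \int_0^t\Im s(u+i)\,du=\sum_j[\arctan x_j-\arctan(x_j-t)].
\]
We have $\arctan x=\frac\pi2\sgn x-x/(1+x^2)+O(1/(1+x^2))$.  So the last sum
differs from $\pi\mathcal N(t)$ by at most $C(|s(i)|+|s(t+i)|)$.  This proves
the bound.  The final assertion follows from the Borel--Cantelli lemma with
$p=8$, applied at integer $t$ on both sides of the origin.

\begin{proposition}\label{prop:bulk}
The zeros of any two bulk limit states with $\lambda$ equal to Lebesgue measure
have the same law.
\end{proposition}

Let $(x_j)$ and $(x_j')$ be the two sequences, taken independent.  Fix $k\ge1$
and $g\in C_c^1((0,\infty)^k)$.  For an increasing sequence $u$ with gaps
$d_j=u_{j+1}-u_j$, put
\[
 \Gamma_n(u)=\frac1n\sum_{j=1}^{n-k}g(d_j,\dots,d_{j+k-1}).
\]
By lemmas~\ref{lem:stat} and~\ref{lem:rigid}, $\EE\Gamma_n(x)$ tends to the
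Palm expectation of $g$ evaluated at $k$ consecutive gaps.  These expectations
determine the Palm measure, and with it the law of a simple stationary process
of intensity one~\cite[Chapter~13]{DV}.  So it suffices to show that
$\Gamma_n(x)-\Gamma_n(x')\to0$ in probability.

We may replace $x,x'$ by the dilated sequences
\[
 y_j=\frac{(n+1)x_j}{x_{n+1}},\qquad y_j'=\frac{(n+1)x_j'}{x_{n+1}'},
\]
since the dilation factors tend to one.  Condition on all $x_j,x_j'$ with
$j\notin[1,n]$.  By (C2), the vectors $y=(y_1,\dots,y_n)$ and
$y'=(y_1',\dots,y_n')$ are then independent.  Their densities $\rho,\rho'$ are
of the form~\eqref{eq:DLR} on the same simplex $0<u_1<\dots<u_n<n+1$.

\emph{Concentration.}  The function $\log\rho(u)-\beta\sum_{j<n}\log d_j$ is
concave.  Let $u,\tilde u$ have gaps $d_j,\tilde d_j$, and put
$t_j=|d_j-\tilde d_j|/(d_j+\tilde d_j)$.  Then
\[
 \rho\Bigl(\frac{u+\tilde u}2\Bigr)^2\ge\rho(u)\rho(\tilde u)\prod_{j<n}(1-t_j^2)^{-\beta}
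 \ge\rho(u)\rho(\tilde u)\,e^{\beta\sum t_j^2}.
\]
Since $g$ is bounded and Lipschitz in logarithmic coordinates,
\[
 |\Gamma_n(u)-\Gamma_n(\tilde u)|\le\frac Cn\sum_jt_j
 \le C\Bigl(\frac1n\sum_jt_j^2\Bigr)^{1/2}.
\]
Let $\bar\Gamma$ be a median of $\Gamma_n$ under $\rho$, and let $\eta>0$.
Apply proposition~\ref{prop:PL} to the restrictions of $\rho$ to
$\{\Gamma_n\le\bar\Gamma\}$ and $\{\Gamma_n\ge\bar\Gamma+\eta\}$, and likewise
on the other side of the median.  We obtain
\begin{equation}\label{eq:conc}
 \rho(|\Gamma_n-\bar\Gamma|\ge\eta)\le4e^{-c_1\eta^2n},
\end{equation}
where $c_1>0$ depends only on $\beta$ and $g$.

\emph{Exchange.}  We have $\rho(y)\rho'(y')=e^{\beta\CI}\rho(y')\rho'(y)$,
where
\[
 \CI=\sum_{l=1}^n\sum_{j\notin[1,n]}
 \log\frac{|y_l-y_j|\,|y_l'-y_j'|}{|y_l'-y_j|\,|y_l-y_j'|}.
\]
Hence~\eqref{eq:conc} gives
\[
 \PP\bigl(|\Gamma_n(y')-\bar\Gamma|\ge\eta,\ \beta\CI\le c_1\eta^2n/2\bigr)
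 \le4e^{-c_1\eta^2n/2}.
\]
If $\max(\CI,0)/n\to0$ in probability, then both $\Gamma_n(y)-\bar\Gamma$ and
$\Gamma_n(y')-\bar\Gamma$ tend to zero in probability, and we are done.

\emph{Estimate of $\CI$.}  From here on, constants may be random but do not
depend on $n$.  By lemma~\ref{lem:rigid}, for $1\le l\le n$ and all $j$,
\[
 |y_l-l|\le Cn^{1/4},\qquad|y_j-j|\le C(n^{1/4}+|l-j|n^{-3/4}),
\]
and the same holds for $y'$.  We split the pairs $(l,j)$ into three ranges.
\begin{itemize}
\item Suppose $|l-j|\ge n^{1/3}$ and $|j|\le n^2$.  Up to sign, the summand is
  the integral of $(u-v)^{-2}$ over $u$ between $y_l,y_l'$ and $v$ between
  $y_j,y_j'$.  For large $n$ we have $|u-v|\ge|l-j|/2$ there.  So the summand
  is at most $C(n^{1/2}|l-j|^{-2}+n^{-1/2}|l-j|^{-1})$.  These pairs contribute
  $O(n^{1/2}\log n)$.
\item Suppose $|j|>n^2$.  Group $j$ with $-j$, and note that
  $y_j+y_{-j}=O(|j|^{1/4})$.  On $[0,n+1]$ we get
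  \[
   \Bigl|\sum_{|j|>n^2}\frac1{u-y_j}\Bigr|\le C\sum_{j>n^2}\frac{n+j^{1/4}}{j^2}\le\frac Cn,
  \]
  and the same holds for $y'$.  These pairs contribute at most
  $Cn^{-1}\sum_l|y_l-y_l'|=O(n^{1/4})$.
\item There are at most $2n^{2/3}$ pairs with $|l-j|<n^{1/3}$.  Each
  contributes at most $C\log n$, provided $x_1$, $x_1'$, $x_{n+1}-x_n$ and
  $x_{n+1}'-x_n'$ all exceed $n^{-2}$.  This proviso holds with probability
  tending to one.  Indeed, $x_1>0$, and $x_n\le2n$ eventually.  Moreover the
  two-level function~\eqref{eq:corr} is locally bounded and translation
  invariant.  So the expected number of gaps of length at most $n^{-2}$
  starting in $(0,2n]$ is $O(1/n)$.
\end{itemize}
Thus $\CI\le Cn^{2/3}\log n$ with probability tending to one.  This proves the
proposition.

\subsection{Conclusion of the Proofs}

The Gaussian and Laguerre ensembles of section~\ref{sec:ens} satisfy (H1)--(H3)
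at $z_o=0$, with $\mu_r=\lambda_a$.  Their scalings agree
with~\eqref{eq:local}.  By proposition~\ref{prop:compact} there is therefore a
limit state $(E^\circ,\lambda_a,Q_n^\circ)$ whose zeros form $\Sine$ or
$\Bess$, according to the regime.

Assume statement~(1) of theorem~\ref{thm:main}.  Every limit state produced by
proposition~\ref{prop:compact} then has $\lambda=\lambda_a$.  By
propositions~\ref{prop:edge} and~\ref{prop:bulk}, its zeros have the same law
as those of $E^\circ$.  This proves~(2).  By~\eqref{eq:campbell}, the
function~\eqref{eq:corr} is the $n$-level correlation function of this process
relative to $\lambda_a$.  It is continuous and $\lambda_a$ has support
$\Lambda$, so it does not depend on the subsequence.  This
proves~\eqref{eq:main}.

Conversely, assume~(2), and let $(E,\lambda,Q_n)$ be a subsequential limit.  By
lemma~\ref{lem:structure}, $E$ has the same law as $E^\circ$.  The case $n=1$
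of~\eqref{eq:campbell} then gives
\begin{equation}\label{eq:converse}
 |G(x)|^\beta\,d\lambda(x)\,dQ_1(G)=|G(x)|^\beta\,d\lambda_a(x)\,dQ_1^\circ(G).
\end{equation}
Suppose $\lambda$ had an atom at $t$.  Then~\eqref{eq:converse} would force
$G(t)=0$ for $Q_1$-almost every $G$.  By~\eqref{eq:campbell}, $E(t)$ would
vanish almost surely, which is false for $E^\circ$.  So $\lambda$ has no atoms.
Hence neither product measure charges $\{G(x)=0\}$, and we may cancel
$|G(x)|^\beta$ in~\eqref{eq:converse}.  It follows that $\lambda$ is a multiple
of $\lambda_a$.  The normalization $\mu_r(J_1)=|J_1|$ gives
$\lambda=\lambda_a$.  Thus $\mu_{r_R}\to\lambda_a$, and~(1) follows because
$r_{R+1}/r_R\to1$.  This completes the proof of theorem~\ref{thm:main}.

It remains to prove corollary~\ref{cor}.  For polynomials of degree less than
$R$, regularity implies
\[
 \max_S|P|^\beta\le e^{o(R)}\int|P|^\beta d\mu.
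\]
For $\beta\ge2$ this follows from H\"older's inequality, and for $\beta<2$ from
$|P|^2\le|P|^\beta\max_S|P|^{2-\beta}$.  Applying it to each variable in turn
gives $\max_{S^R}|\Van|^\beta\le e^{o(R^2)}Z_R$.  For every $\varepsilon>0$ it
follows that $|\Van(\bfx)|\ge e^{-\varepsilon R^2}\max_{S^R}|\Van|$ with
probability tending to one.  Configurations which maximize $|\Van|$ up to a
factor $e^{o(R^2)}$ are asymptotically distributed according to the equilibrium
measure.  This is a consequence of the lower semicontinuity of the logarithmic
energy and the uniqueness of its minimizer~\cite[Section~III.1]{SaT}.  The
equilibrium measure of $S$ has a positive continuous density in the interior,
with inverse square root singularities at the endpoints.  So (H1) holds, and
(H2) is trivial.

In the last two cases of the corollary, (H3) and statement~(1) are immediate
from the continuity of $h$.  In the first case we use Lebesgue's
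differentiation theorem.  At almost every $z_o$ in the interval, the
distribution function of $\mu$ has derivative $w(z_o)\in(0,\infty)$, and the
averages of $\log^-w$ over $[z_o-r,z_o+r]$ stay bounded as $r\to0$.  The first
fact gives statement~(1) and $\omega(r)\sim rw(z_o)$.  The second then gives
(H3), since $w_r(t)=r\,w(z_o+rt)/\omega(r)$.

\end{document}
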